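\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bz}{{\mathbb B}}
\newcommand{\rz}{{\mathbb R}}
\newcommand{\intb}{{\rm int}\,{\mathbb B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\cicomp}{\mathcal{C}^\infty_{\rm comp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{{\rm dist}}
\newcommand{\skp}[2]{\langle#1,#2\rangle}

\begin{document}

\title[Wave Propagators of Cone Differential Operators]
      {$L_p$-Estimates for Wave Propagators\\
       on Manifolds with Conical Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
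\keywords{Wave equation, Manifolds with conical singularities, Resolvent,
Diffraction, O-minimality.}

\begin{abstract}
We consider the Friedrichs extension $A$ of a nonnegative cone differential
operator of Laplace type on a compact manifold $B$ with conical singularities.

We prove that the wave group $e^{it\sqrt A}$ loses at most
$(\dim B-1)|\frac1p-\frac12|+\eps$ derivatives in $L_p(B)$, for all times and
all $p$ in a range given by the conormal symbol. Up to $\eps$, this is the loss
found by Seeger, Sogge and Stein on closed manifolds. No condition is imposed on
the geodesic flow, and the metric need not be an exact cone near the tips.

An example shows that, in contrast to the smooth case, $\eps$ cannot be omitted
when $\dim B\ge3$. Applications concern the Cauchy problem in $L_p$ on compact
conic manifolds and on infinite cones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
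In 1980, Peral \cite{Pe} and Miyachi \cite{Mi} determined how much regularity a
Euclidean wave loses in $L_p$. On $\rz^{n+1}$ the operator
$(1+\Delta)^{-s/2}e^{it\sqrt\Delta}$, $t\ne0$, is bounded on $L_p$,
$1<p<\infty$, precisely when $s$ is at least
 $$s_p=n\,\Big|\frac1p-\frac12\Big|.$$
Seeger, Sogge and Stein \cite{SSS} showed in 1991 that the same loss suffices on
every closed manifold and for all times. Their proof uses that the wave group is
a Fourier integral operator.

On manifolds with conical singularities, the $L_p$-theory of evolution equations
has mainly been a parabolic one. Coriasco, Schrohe and Seiler \cite{CSS} proved
that elliptic cone operators have bounded imaginary powers and deduced maximal
regularity; see \cite{ScSe} for the $H_\infty$-calculus. These results rest on a
description of the resolvent in a sector which makes a positive angle with the
spectrum. The wave group is out of reach of such a calculus. For the Laplacian,
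arguments based on heat kernel bounds give polynomial growth of the imaginary
powers \cite{SiWr}, but for the wave group they only give a loss of
$(n+1)|\frac1p-\frac12|$.

The difficulty is diffraction. A wave which hits a tip leaves it in all
directions \cite{ChTa}, \cite{MeWu}, and the propagator ceases to be a Fourier
integral operator; see \cite{FHH} for its structure on flat surfaces. On an
\emph{exact} infinite cone one can separate variables. In this way M\"uller and
Seeger \cite{MuSe} obtained estimates in mixed norms, Li and Lohou\'e \cite{LiLo}
treated cross-sections of injectivity radius greater than $\pi$, and Li \cite{Li}
proved the $L_p$-estimate for $s>s_p$ for the Laplacian over any cross-section.
Gao, Wang, Xu and Zhang \cite{GWXZ} added magnetic potentials, again for
injectivity radius greater than $\pi$, and left the general case open. Dispersive
estimates, in contrast, are affected by conjugate points \cite{JiZh}.

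On a compact manifold which is an exact cone near each tip, these results apply
for short times. They cannot be iterated, because the losses add up. To our
knowledge, the exponent $s_p$ has been obtained neither for waves that are
diffracted repeatedly on a general conic manifold, nor, even for short times, for
metrics that are not exact cones.

We treat both cases. We work on the blown-up space $\bz$, a compact manifold of
dimension $d=n+1\ge2$ with boundary $X$. Near $X$ the metric is
$dr^2+r^2h(r)$, where $h(r)$ is a smooth family of metrics on $X$. We consider
cone differential operators
 \begin{equation}\label{op}
  A=\nabla^*\nabla+r^{-2}V\ge0
 \end{equation}
on a Hermitian vector bundle, with their Friedrichs extension. Examples are the
Laplacian on functions and forms, squares of Dirac operators, and Schr\"odinger
operators with inverse square or Aharonov--Bohm potentials. Let $\nu_0\ge0$ be
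the distance from $\frac{n-1}2$ to the nearest root of the conormal symbol of
$A$. We prove:
 \begin{itemize}
  \item[i)] If $1<p<\infty$, $|\frac1p-\frac12|<\frac{1+\nu_0}{d}$ and $s>s_p$,
   then $(1+A)^{-s/2}e^{it\sqrt A}$ is bounded on $L_p(B)$, locally uniformly in
   $t\in\rz$ (Theorem \ref{main}).
  \item[ii)] In every dimension $d\ge3$ there are a manifold with one conical
   point and a time $t$ such that $(1+\Delta)^{-s_p/2}e^{it\sqrt\Delta}$ is
   unbounded on $L_p(B)$ for all $p\ne2$ (Theorem \ref{failure}).
 \end{itemize}
Thus the exponent of Seeger, Sogge and Stein survives any number of diffractions,
while their endpoint estimate does not. The condition on $p$ says that
$r^{\nu_0-(n-1)/2}$, the most singular behavior in the domain of $A$, belongs to
$L_p$ and $L_{p'}$. For the Laplacian on functions it is void.

The proof of i) does not describe the wave front. It shows instead that a wave of
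frequency $\lambda$, issued from a ball of radius $1/\lambda$, has low complexity
in the sense of real algebraic geometry. There are two steps.

First we expand the resolvent at distance $\log\lambda$ from the spectrum of
$\sqrt A$ (Theorem \ref{resolvent}). Hadamard's parametrix exists on a full
neighborhood of the diagonal of $\bz\times\bz$, that is, on narrow sectors
reaching down to the tip. A geodesic near a tip crosses only boundedly many such
sectors. Therefore a bounded number of these parametrices and of outgoing
solutions from the tips suffices on any bounded time interval.

The result is an oscillatory integral in boundedly many variables, with a phase
that may be arbitrarily degenerate. In the second step we approximate its
integrand by polynomials on $\lambda^\eps$ semialgebraic sets. By o-minimality,
the wave is then, along each coordinate line, close to a spline with
$\lambda^\eps$ knots. Since it has frequency $\lambda$, it must concentrate near
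the knots, and this is the gain from $n+1$ to $n$.

Several of the tools are borrowed. Reducing smooth data to semialgebraic data on
small cubes is Yomdin's idea \cite{Yo}. The theorem of Comte, Lion and Rolin
\cite{CLR} was applied to oscillatory integrals by Basu, Guo, Zhang and
Zorin-Kranich \cite{BGZZ}. At the tips we commute with a tangential operator and
with the generator of dilations, as Melrose and Wunsch \cite{MeWu} do. The
iteration resembles the multiple reflection expansion of Balian and Bloch
\cite{BaBl}. We do not decide the case $s=s_p$ for short times or for surfaces,
and we do not treat other closed extensions.

Section \ref{complexity} contains the semialgebraic argument, which is
independent of the geometry. Section \ref{diffop} introduces the operators, and
Sections \ref{sec:res} and \ref{sec:wave} prove i). The example for ii) is in
Section \ref{example}. In Section \ref{cauchy} we solve the Cauchy problem in
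$L_p$ and remove the hypothesis on the injectivity radius in \cite{GWXZ}. An
appendix constructs the geodesics needed for Hadamard's parametrix, and Section
\ref{notation} lists our conventions.

\section{Integrals of functions of low complexity}\label{complexity}
All functions depend on a large parameter $\lambda$. They may depend on further
parameters, with respect to which all constants are uniform.

\begin{definition}
A function $a$ on a box $I\subset\rz^k$ with $|a|\le\lambda^C$ has
\emph{complexity at most} $\mu$ if for all $N,\eps>0$ there is an $M$ with the
following property. For large $\lambda$, the box $I$ is the disjoint union of at
most $M\lambda^{\mu+\eps}$ sets, each defined by at most $M$ strict or non-strict
polynomial inequalities of degree at most $M$, and on each of these sets $a$
differs by at most $\lambda^{-N}$ from a polynomial of degree at most $M$.
\end{definition}

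\begin{lemma}\label{rules}
\begin{itemize}
 \item[a)] The complexity of a sum or a product is at most the sum of the
  complexities. It does not increase if we freeze variables, rescale the box, or
  extend by zero to a larger box.
 \item[b)] Let $G$ have complexity at most $\mu$ on a box $I'\subset\rz^l$ and be
  H\"older continuous with constant $\lambda^C$. If $(a_1,\ldots,a_l)$ takes
  values in $I'$ and $a_i$ has complexity at most $\mu_i$, then
  $G(a_1,\ldots,a_l)$ has complexity at most $\mu+\sum\mu_i$.
 \item[c)] Suppose $|D^\alpha a|\le C_\alpha\lambda^{C+\mu|\alpha|}$ on
  $[0,1]^k$ for all $\alpha$. Here $D_i$ is either $\partial_i$ or
  $x_i\partial_i$, and in the second case $a$ vanishes for
  $x_i\le\lambda^{-C}$. Then $a$ has complexity at most $k\mu$.
\end{itemize}
\end{lemma}
\begin{proof}
For a), take common refinements. For b), replace the $a_i$ by their approximating
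polynomials, truncated so as to take values in $I'$, and pull back the partition
for $G$. For c), use Taylor's formula on boxes whose $i$-th side has length
comparable to $\lambda^{-\mu-\eps}$ or $\lambda^{-\mu-\eps}x_i$, respectively.
\end{proof}

We use the following known facts.
\begin{itemize}
 \item[(O1)] If $S\subset\rz^l\times[0,1]^k$ is semialgebraic, then the volume of
  the fiber $S_x$ is a polynomial in globally subanalytic functions of $x$ and
  their logarithms \cite{CLR}. In particular it is definable in the structure
  $\rz_{\rm an,exp}$, which is o-minimal \cite{DMM}.
 \item[(O2)] Given a family of functions on $[0,1]$ which is definable in an
  o-minimal structure, and given $K$, there is an $M'$ with the following
  property. For each member, $[0,1]$ splits into at most $M'$ intervals, inside
  which the function is $\mathcal C^{K+1}$ and none of its first $K+1$
  derivatives changes sign \cite[Chapters 3 and 7]{Dr}.
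\end{itemize}

\begin{proposition}\label{spline}
Let $a(s,\theta)$ have complexity at most $\mu$ on $[0,1]^{1+k}$, and put
$F(s)=\int a(s,\theta)\,d\theta$. For all $N,\eps>0$ there are an $M$ and a
piecewise polynomial $\tilde F$, of degree at most $M$ and with at most
$M\lambda^{\mu+\eps}$ knots, such that $\|F-\tilde F\|_{L_1}\le\lambda^{-N}$.
\end{proposition}
\begin{proof}
We may assume that $a$ is real. Up to an error $\lambda^{-N-1}$, $F$ is a sum of
$O(\lambda^{\mu+\eps})$ functions $\int_{S_s}P(s,\theta)\,d\theta$, where $S$ is
a set of the partition and $|P|\le2\lambda^C$ on $S$. After division by
$2\lambda^C$, each of them is the difference of the two functions
 $$v(s)={\rm vol}\,\{(\theta,u)\in[0,1]^{k+1}\mid(s,\theta)\in S,\
   2\lambda^Cu<\pm P(s,\theta)\}.$$
Regard the coefficients of all polynomials involved as parameters. By (O1), $v$
then belongs to one of finitely many definable families, which do not depend on
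$\lambda$.

Let $J$ be one of the intervals from (O2). Then $|v^{(j)}|$ is monotone on $J$
for $1\le j\le K$. Apply the mean value theorem to $v^{(j-1)}$ on the side of $s$
on which $|v^{(j)}|$ is larger. Since $0\le v\le1$, induction gives
 $$|v^{(j)}(s)|\le C_j\,\dist(s,\partial J)^{-j},\qquad j\le K.$$
Replace $v$ by zero within distance $\lambda^{-K}$ of $\partial J$. Divide the
rest of $J$ into $O(\lambda^\eps\log\lambda)$ intervals of length comparable to
$\lambda^{-\eps}\dist(\cdot,\partial J)$, and replace $v$ on each by a Taylor
polynomial. The error is $O(\lambda^{-\eps K}+\lambda^{-K})$ in $L_1$. For large
$K$ the sum of all these approximations is accurate enough. It has
$O(\lambda^{\mu+3\eps})$ knots, and $\eps$ was arbitrary.
\end{proof}

\section{Cone differential operators of Laplace type}\label{diffop}
We fix a collar $[0,1[\,\times X$ with coordinates $(r,y)$, on which the metric is
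$dr^2+r^2h(r)$. We extend $r$ to a smooth function on $\bz$ with $r\ge1$ off the
collar. The bundle, its metric connection $\nabla$, and the Hermitian
endomorphism $V$ in \eqref{op} are smooth up to the boundary. The spaces $L_p(B)$
refer to the Riemannian measure on $\intb$. By $D^\alpha$ we denote a product of
$|\alpha|$ totally characteristic derivatives, that is, of $r\partial_r$ and
$\partial_{y_i}$ near the boundary.

Trivialize the bundle over the collar by radial parallel transport, and multiply
sections by $r^{(n-1)/2}G^{1/2}$, where $G$ is the ratio of the volume densities
of $h(r)$ and $h(0)$. Then $L_2$ becomes $L_2(r\,dr;L_2(X))$, and
 \begin{equation}\label{normal}
  A=-\partial_r^2-r^{-1}\partial_r+r^{-2}\Theta(r).
 \end{equation}
Here $\Theta(r)$ is a smooth family of self-adjoint elliptic second order
operators on $X$ with scalar principal symbol, and
 $$\Theta_0:=\Theta(0)=\nabla_X^*\nabla_X+V|_X+\tfrac14(n-1)^2.$$
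Dilating test functions shows that $A$ can be bounded below only if
$\Theta_0\ge0$. Let $\nu_0^2$ be the smallest eigenvalue of $\Theta_0$. By
G\aa rding's inequality,
 \begin{equation}\label{garding}
  \Theta(r)\ge c\,\Theta_0-Cr,\qquad\Theta(r)\ge\nu_0^2-Cr,\qquad r\le\tfrac34.
 \end{equation}
In $L_2(r\,dr)$ we have Hardy's inequality
 \begin{equation}\label{hardy}
  \|r^{-a}u\|\le C_a\|u\|^{1-a}\|\partial_ru\|^a,\qquad0\le a<1.
 \end{equation}

Let $q$ be the closed quadratic form of $A$. For bounded real Lipschitz functions
$w$,
 \begin{equation}\label{ims}
  q(wu)={\rm Re}\,q(u,w^2u)+\|\,|\nabla w|\,u\|^2.
 \end{equation}
This implies the Davies--Gaffney estimate and hence finite propagation speed
\cite{Si}. Thus, if $\gamma$ is even and ${\rm supp}\,\hat\gamma\subset[-1,1]$,
then $\gamma(\sqrt A/\lambda)$ enlarges supports by at most $1/\lambda$. We shall
also use the interior elliptic estimates for $A$ on balls of radius $R\le cr$.
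After rescaling to unit size they hold uniformly.

\begin{lemma}\label{sobolev}
Let $2\le p<\infty$ and $\frac12-\frac1p<\frac{1+\nu_0}d$. There is a $k$ such
that
 $$\|u\|_p\lesssim\lambda^{d(\frac12-\frac1p)}\|u\|_{(k)},\qquad
   \|u\|_{(k)}:=\sum_{j\le k}\lambda^{-2j}\|A^ju\|,\qquad\lambda\ge2.$$
\end{lemma}
\begin{proof}
Put $\varpi=\min(\lambda r,1)$. We claim that
$\|\varpi^{-a}u\|\lesssim\|u\|_{(k)}$ if $a<1+\nu_0$ and $k$ is large. For $a<1$
this follows from \eqref{garding} and \eqref{hardy}.

Let $1\le a<1+\nu_0$. By \eqref{garding},
$q(u)\ge(\nu_0^2-\eps)\|u/r\|^2-C_\eps\|u\|^2$. Apply \eqref{ims} with
$w=\min(\varpi^{1-a},M)$, for which $|\nabla w|\le(a-1)w/r$. Since
$\lambda/\varpi=\max(1/r,\lambda)$, we obtain
 $$\lambda^2\|wu/\varpi\|^2\lesssim
   \|\varpi wAu\|\,\|wu/\varpi\|+\lambda^2\|wu\|^2.$$
As $M\to\infty$ this gives
$\|\varpi^{-a}u\|\lesssim\lambda^{-2}\|\varpi^{2-a}Au\|+\|\varpi^{1-a}u\|$, and
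the claim follows by induction.

Elliptic estimates on balls of radius $c\min(r,1/\lambda)$ now yield
$|u|\lesssim\lambda^{d/2}\varpi^{a-d/2}\|u\|_{(k)}$ with a larger $k$. Choose
$a>d(\frac12-\frac1p)$. On $\{r\le1/\lambda\}$ we integrate this bound, and on
the complement we interpolate it with the $L_2$-norm.
\end{proof}

Let $d_0$ be the distance of a smooth metric on $\bz$ which equals $dr^2+h(0)$
near the boundary. Two points at small $d_0$-distance may have an arbitrary
ratio $r_x/r_z$. The next lemma is proved in the Appendix.

\begin{lemma}\label{geod}
There are $\delta_0>0$, an open set $\calU\subset\intb\times\intb$ containing all
pairs with $d_0(x,z)<\delta_0$, and a smooth family of geodesics $\gamma_{xz}$
from $z$ to $x$, $(x,z)\in\calU$, which contains the initial arcs of its members,
the short geodesics, and the short radial segments. Let $\ell(x,z)$ be the length
of $\gamma_{xz}$.
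\begin{itemize}
 \item[a)] The function $\ell^2$ is smooth, and
  $$|D^\alpha\ell^2|\lesssim(r_x+r_z)^2,\qquad
    |D^\alpha D_x\ell^2|\lesssim r_x(r_x+r_z).$$
  The same holds with $x$ and $z$ exchanged.
 \item[b)] If $r_x,r_z\le\delta_0$, the angle between $\dot\gamma_{xz}$ and
  $\partial_r$ decreases along $\gamma_{xz}$ by at least a quarter of the
  distance between $y_x$ and $y_z$ in $(X,h(0))$.
 \item[c)] Put $\mathsf m=-\Delta_x(\ell^2/2)-d$. The smooth solutions of
  Hadamard's transport equations
  $$(\ell\nabla_{\partial_\ell}+j+\tfrac12\mathsf m)u_j=-A_xu_{j-1},\qquad
    u_{-1}=0,\quad u_0(z,z)={\rm Id},$$
  satisfy, for $r_x,r_z\ge1/\lambda$ and with $C$ independent of $\alpha$ and $j$,
  $$|D^\alpha u_j|\le C_{\alpha j}\,\lambda^C(\log\lambda)^{C_{\alpha j}}
    (r_xr_z)^{-j}.$$
\end{itemize}
\end{lemma}

We fix $\delta>0$ much smaller than $\delta_0$. If $d_0(x,z)\ge\delta/2$, then
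$\ell\ge\dist(x,z)\gtrsim r_x+r_z$. Wherever $\ell\gtrsim r_x+r_z$, part a) gives
 \begin{equation}\label{dl}
  |D^\alpha\ell|\lesssim r_x+r_z,\qquad|D^\alpha D_x\ell|\lesssim r_x,\qquad
  |D^\alpha D_z\ell|\lesssim r_z.
 \end{equation}

\section{The resolvent close to the spectrum}\label{sec:res}
Fix $T>0$ and $0<\kappa<\frac14$, and put
 $$\rho=\lambda^{\kappa-1},\qquad
   \Gamma=\{\omega=\sigma+i\log\lambda\mid\lambda/2\le\sigma\le2\lambda\},\qquad
   R(\omega)=(A-\omega^2)^{-1}.$$
Note that $\|R(\omega)\|\le1$ on $\Gamma$. From now on $D^\alpha$ may also contain
factors $\omega\partial_\omega$. We fix a smooth function $\zeta$ with $\zeta=1$
on $[0,1]$ and $\zeta=0$ on $[2,\infty[$, and we let $\zeta^c=1-\zeta$.

\begin{definition}
\begin{itemize}
 \item[a)] A function $a$ of $\omega\in\Gamma$ and of one or more points of
  $\intb$ is \emph{$\mu$-regular} if
  $|D^\alpha a|\le C_\alpha\lambda^{C+\mu|\alpha|}$ for all $\alpha$.
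 \item[b)] A kernel is \emph{elementary} if it equals $e^{i\omega\Phi}a$, where
  $a$ is $2\kappa$-regular and supported in $r_x,r_z\ge\rho$, and either
  $\Phi=r_x+r_z$, or $\Phi=\ell$ and $d_0\le\delta$ on the support of $a$.
 \item[c)] A section $f$ is a \emph{localized datum} if it is supported in a ball
  of radius $2/\lambda$ and $\|A^kf\|\le C_k\lambda^{2k}$ for all $k$.
\end{itemize}
\end{definition}

We recall Hadamard's construction \cite[Section 17.4]{Ho}. Let $F_j(|x|)$ be the
inverse Fourier transform of $j!\,(|\xi|^2-\omega^2)^{-j-1}$ on $\rz^d$. The
transport equations give, on $\calU$,
 \begin{equation}\label{hadamard}
  (A_x-\omega^2)\sum_{j\le J}u_jF_j(\ell)=\delta_z+(A_xu_J)F_J(\ell).
 \end{equation}
The function $F_j(\ell)$ is a constant multiple of
$(\ell/\omega)^{j+1-d/2}H^{(1)}_{j+1-d/2}(\omega\ell)$. Hence
$F_j=e^{i\omega\ell}f_j$ with
 \begin{equation}\label{hankel}
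  |(\omega\partial_\omega)^k(\ell\partial_\ell)^lf_j|\lesssim
  \lambda^d(\lambda^{-2}+\ell/\lambda)^j\big(1+(\lambda\ell)^{-n}\big).
 \end{equation}
The last factor can be omitted if $j>d/2$. Choose
$\chi\in\mathcal C^\infty(\bz\times\bz)$ equal to $1$ for $d_0\le\delta/2$ and
supported in $d_0<\delta$, and put
 \begin{equation}\label{H}
  H(x,z)=\zeta^c(r_x/\rho)\,\chi(x,z)\,\zeta^c(r_z/3\rho)\sum_{j\le J}u_jF_j(\ell).
 \end{equation}

\begin{theorem}\label{resolvent}
There is an integer $m$, depending only on $T$ and the geometry, with the
following property. Given $N$, let $J$ be large. Then for every localized datum
$f$ and $\omega\in\Gamma$,
 \begin{equation}\label{expansion}
  R(\omega)f=v_0+(H+K)\sum_{k<m}Q^kf_0+R(\omega)Q^mf_0+O(\lambda^{-N})
  \quad\text{in }L_2,
 \end{equation}
where
\begin{itemize}
 \item[i)] either $f$ is supported in $r\ge6\rho$, $v_0=0$ and $f_0=f$; or
  $e^{-i\omega r}v_0$ is $2\kappa$-regular on $r>12\rho$, and $e^{-i\omega r}f_0$
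  is $2\kappa$-regular and supported in $\frac14\le r\le\frac12$;
 \item[ii)] $Q$ is a sum of three elementary kernels, and $K$ is elementary on
  $r_x>12\rho$;
 \item[iii)] up to a kernel which is $O(\lambda^{-\infty})$, $Q^m$ is a sum of
  products of $m$ elementary kernels whose phases add up to at least $T+1$ on the
  support of the amplitudes.
\end{itemize}
\end{theorem}

It is essential that $m$ does not depend on $\kappa$. The proof removes two errors
of $H$. The error caused by $\chi$ is fed into $H$ again. The error near the tips
is removed by an outgoing solution, which we construct first.

\begin{proposition}\label{tip}
Let $f(\omega)$ be holomorphic near $\Gamma$, supported in $r\le12\rho$, and
satisfy $\|D^\alpha f\|\le C_\alpha\lambda^{C+\kappa|\alpha|}$. Then there is a
section $v$ in the domain of $A$, supported in $r\le\frac12$ and depending
linearly on $f$, such that
 $$(A-\omega^2)v=f-f',\qquad{\rm supp}\,f'\subset\{\tfrac14\le r\le\tfrac12\}.$$
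Both $e^{-i\omega r}v$ and $e^{-i\omega r}f'$ are $2\kappa$-regular on $r>12\rho$.
\end{proposition}
\begin{proof}
We use the form \eqref{normal} on $\rz_+\times X$. We replace $\Theta(r)$ by
$\Theta(\varsigma(r))$, where $\varsigma$ is smooth with values in $[0,\frac34]$,
$\varsigma(r)=r$ for $r\le\frac12$, and $\varsigma(r)=0$ for $r\ge1$. Let $P$ be
the resulting operator minus $\omega^2$. Let $\calE$ be the closure of the test
sections in the norm
 $$\|u\|_\calE^2=\|\partial_ru\|^2+\|r^{-1}\Theta_0^{1/2}u\|^2+\lambda^2\|u\|^2.$$
By \eqref{hardy}, $\|r^{-1/2}u\|^2\lesssim\lambda^{-1}\|u\|_\calE^2$. Hence, if
$B(r):H^1(X)\to L_2(X)$ is uniformly bounded, then
 \begin{equation}\label{small}
  \|r^{-1}B\|_{\calE\to\calE^*}\lesssim\lambda^{-1}.
 \end{equation}
The operator $P:\calE\to\calE^*$ is bounded. We take the imaginary part and the
real part of $\skp{Pu}{u}$ and use \eqref{garding}. This shows that $P$ is
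invertible, with
 \begin{equation}\label{basic}
  \|u\|_\calE\lesssim\frac{\lambda}{\log\lambda}\,\|Pu\|_{\calE^*}.
 \end{equation}
Let $\hat v=P^{-1}f$. We shall take $v=\zeta(4r)\hat v$, so it suffices to show
that $e^{-i\omega r}\hat v$ is $2\kappa$-regular on $12\rho<r\le1$.

\emph{Tangential derivatives.} Put $\Lambda=(1+\Theta_0)^{1/2}$ and
$\Lambda_\eps=\Lambda^k(1+\eps\Theta_0)^{-k/2}$. These are pseudodifferential
operators with scalar principal symbols, and $\Theta(r)-\Theta_0=O(r)$. Therefore
$\Lambda_\eps P\Lambda_\eps^{-1}=P+r^{-1}B_\eps$, where $B_\eps(r)$ is of first
order uniformly in $r$ and $0<\eps\le1$. For large $\lambda$, \eqref{small} and
\eqref{basic} allow us to absorb this term. Letting $\eps\to0$, we get
 \begin{equation}\label{tangential}
  \|\Lambda^ku\|_\calE\le C_k\lambda\,\|\Lambda^kPu\|_{\calE^*}.
 \end{equation}

\emph{Dilations.} Let $S=\omega\partial_\omega-r\partial_r$. The section
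$\hat v(e^s\omega,e^{-s}r)$ solves the equation with $\Theta(e^{-s}r)$ in place of
$\Theta(r)$ and with right-hand side $e^{-2s}f(e^s\omega,e^{-s}r)$. This operator
depends smoothly on $s$ in $\calL(\calE,\calE^*)$. Differentiating at $s=0$, we
find that $S^j\hat v\in\calE$ and
 $$PS^j\hat v=(S-2)^jf-\sum_{i=1}^j\binom ji r^{-2}
   \big((-r\partial_r)^i\Theta\big)S^{j-i}\hat v.$$
For $i\ge1$ the operator $(r\partial_r)^i\Theta$ is of second order and $O(r)$. By
\eqref{small}, the $i$-th term therefore has $\|\Lambda^k\cdot\|_{\calE^*}$-norm
at most $C\lambda^{-1}\|\Lambda^{k+1}S^{j-i}\hat v\|_\calE$. Now
\eqref{tangential} and induction on $j$ give
 \begin{equation}\label{dilation}
  \|\Lambda^kS^j\hat v\|_\calE\lesssim\lambda^{C+\kappa(j+k)}.
 \end{equation}

\emph{Radial derivatives.} Put $w=e^{-i\omega r}r^{1/2}\hat v$ and $w_j=S^jw$.
Since $S$ annihilates $e^{i\omega r}$, \eqref{dilation} and the Sobolev embedding
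in $r$ give the case $l=0$ of
 \begin{equation}\label{radial}
  \|r^l\partial_r^lw_j(r)\|_{H^k(X)}\lesssim
  \lambda^r\,\lambda^{C+\kappa(j+k+2l)},\qquad r>12\rho.
 \end{equation}
For $r>12\rho$ we have $r^2(\partial_r^2+2i\omega\partial_r)w=(\Theta-\frac14)w$,
and the operator on the left commutes with $S$. Hence
 $$(\partial_r^2+2i\omega\partial_r)w_j=r^{-2}g_j,\qquad
   g_j=\sum_{i\le j}\binom ji\big((-r\partial_r)^i(\Theta-\tfrac14)\big)w_{j-i}.$$
Moreover $e^{2i\omega r}\partial_rw_j$ is square integrable at infinity, by
\eqref{dilation}. Integration from infinity therefore gives
 $$\partial_r^{l+1}w_j(r)=-\int_0^\infty e^{2i\omega s}\,
   \partial_r^l(r^{-2}g_j)(r+s)\,ds.$$
Since $|e^{2i\omega s}|=\lambda^{-2s}$ and
$\int_0^\infty(r+s)^{-2-l}\,ds\le r^{-1-l}$, \eqref{radial} follows by induction
on $l$. Finally $\omega\partial_\omega=S+r\partial_r$, and the Sobolev embedding
on $X$ completes the proof.
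\end{proof}

The next lemma says that a wave cannot wind around a tip for long.

\begin{lemma}\label{winding}
Let $Q_s=e^{i\omega\ell}a$, where $a$ is $\frac\kappa2$-regular and supported in
$\rho\le r_x,r_z\le\delta/4$ and $\delta/2\le d_0\le\delta$. If
$k_0>32\pi/\delta$, then the kernel of $Q_s^{k_0}$ is $O(\lambda^{-\infty})$.
\end{lemma}
\begin{proof}
The kernel is an integral over $z_1,\ldots,z_{k_0-1}$ with phase
$\Phi=\sum_j\ell(z_{j+1},z_j)$, the length of a broken geodesic. The gradient
$\nabla_j\Phi$ with respect to $z_j$ is the difference of the incoming and the
outgoing unit tangent vectors at $z_j$.

The endpoints of each arc have distance at least $\delta/4$ in $X$. By Lemma
\ref{geod}.b), the angle with $\partial_r$ decreases by at least $\delta/16$ along
each arc. As this angle stays in $[0,\pi]$, the direction must jump by more than
$\delta/32$ at some vertex. Hence $\sum_j|\nabla_j\Phi|^2\ge c$ on the support of
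the amplitude. We integrate by parts with
 $$\Big(i\omega\sum_j|\nabla_j\Phi|^2\Big)^{-1}\sum_j\nabla_j\Phi\cdot\nabla_j.$$
By \eqref{dl}, this is a sum of totally characteristic derivatives in the $z_j$,
with coefficients that are $O((\lambda r_{z_j})^{-1})=O(\lambda^{-\kappa})$
together with all $D^\alpha$-derivatives. Each integration gains
$\lambda^{-\kappa/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resolvent}]
By \eqref{hadamard}, on sections supported in $r\ge6\rho$ we have
 $$(A-\omega^2)H=I-Q'+Q_0,$$
where $Q_0$ contains the remainder $(A_xu_J)F_J$ and $Q'$ contains the derivatives
of the cut-off functions. On the support of $H$,
 $$\frac{\lambda^{-2}+\ell/\lambda}{r_xr_z}\lesssim\frac1{\lambda\rho}
   =\lambda^{-\kappa}.$$
By Lemma \ref{geod}.c) and \eqref{hankel}, therefore,
$Q_0=O(\lambda^{C-\kappa J/2})$.

On the support of $Q'$ either $d_0\ge\delta/2$ or $r_x\le2\rho\le\frac23r_z$. In
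both cases $\ell\gtrsim r_x+r_z$. So $Q'=e^{i\omega\ell}a$ with a
$\frac\kappa2$-regular amplitude $a$. The exponents $C$ here and below do not
depend on $J$. We write $Q'=Q_1+Q_2$ with $Q_2=\zeta(r_x/6\rho)Q'$.

We claim that $|D^\alpha(\ell-r_z)|\lesssim\rho$ on the support of $Q_2$. For
$r_z\le24\rho$ this follows from \eqref{dl}. For $r_z\ge24\rho$ we use that
$\ell=r_z-r_x$ when $y_x=y_z$. We integrate $\partial_{y_x}\ell$ along the
coordinate segment from $y_z$ to $y_x$, on which $\ell\ge r_z/2$, and apply the
second estimate in \eqref{dl}. This proves the claim.

It follows that $f_z=e^{-i\omega r_z}Q_2(\cdot,z)$ is $\kappa$-regular in
$(\omega,x,z)$. We apply Proposition \ref{tip} to $f_z$ and its $z$-derivatives,
and multiply by $e^{i\omega r_z}$. This gives kernels $K$ and $Q_3$ with phase
$r_x+r_z$ such that $(A-\omega^2)K=Q_2-Q_3$. The kernel $Q_3$ is elementary and
supported in $r_x\ge\frac14$, and $K$ is elementary on $r_x>12\rho$.

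Put $Q=Q_1+Q_3$. This kernel is supported in $r_x\ge6\rho$, and on sections
supported in $r\ge6\rho$,
 \begin{equation}\label{step}
  R(\omega)=H+K+R(\omega)Q-R(\omega)Q_0.
 \end{equation}
If $f$ is supported in $r\ge6\rho$, we iterate \eqref{step} $m$ times and obtain
\eqref{expansion}. Otherwise $f$ is supported in $r\le12\rho$, and the elliptic
estimates on dyadic shells give
$\|D^\alpha f\|\lesssim\lambda^{\kappa(|\alpha|+1)}$. By Proposition \ref{tip},
$R(\omega)f=v_0+R(\omega)f_0$ with $v_0,f_0$ as in i), and we iterate
\eqref{step} on $f_0$.

For iii), write $Q_1=Q_s+Q_l$ with
$Q_s=\zeta(8r_x/\delta)\,Q_1\,\zeta(8r_z/\delta)$. Since $d_0\ge\delta/2$ on the
support of $Q_1$, Lemma \ref{winding} applies to $Q_s$. The phases of $Q_l$ and
$Q_3$ are bounded below by a constant $c_0>0$ which depends only on the geometry.
Let $m=k_0(\lceil(T+1)/c_0\rceil+1)$ and expand $(Q_s+Q_l+Q_3)^m$. Each product
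either contains $Q_s^{k_0}$ or has total phase at least $T+1$.
\end{proof}

\section{The wave group of cone differential operators}\label{sec:wave}
We can now prove the main result.

\begin{theorem}\label{main}
Let $A$ be the Friedrichs extension of \eqref{op}, let $1<p<\infty$ satisfy
$|\frac1p-\frac12|<\frac{1+\nu_0}d$, and let $T,\eps>0$. Then
 \begin{equation}\label{dyadic}
  \|e^{it\sqrt A}\beta(\sqrt A/\lambda)\|_{\calL(L_p(B))}\le C\lambda^{s_p+\eps},
  \qquad|t|\le T,\quad\lambda\ge1,
 \end{equation}
uniformly for $\beta$ in bounded sets of smooth functions supported in
$[\frac12,2]$. Consequently, for $s>s_p$,
 $$\sup_{|t|\le T}\|(1+A)^{-s/2}e^{it\sqrt A}\|_{\calL(L_p(B))}<\infty.$$
\end{theorem}

The proof is by interpolation between conservation of energy and the following
estimate. It says that the wave from a localized datum behaves as if it were
supported in a set of measure $\lambda^{-1+\eps}$.

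\begin{proposition}\label{thin}
For localized data $f$ and $|t|\le T$,
 $$\|e^{-it\sqrt A}\beta(\sqrt A/\lambda)f\|_1\le C_\eps\lambda^{-1/2+\eps}.$$
\end{proposition}
\begin{proof}
Let $u=e^{-it\sqrt A}\beta(\sqrt A/\lambda)f$, so that $\|u\|\lesssim1$. We call a
term negligible if it is $O(\lambda^{-N})$, with $N$ at our disposal.

\emph{Step 1: Passage to the resolvent.} Let
$\tilde\beta(a+ib)=\sum_{k\le k_1}\beta^{(k)}(a)(ib)^k/k!$ with $k_1$ large. For
$\mu\ge0$ we apply the Cauchy--Pompeiu formula to
$e^{-it\omega}\tilde\beta(\omega/\lambda)\,2\omega/(\omega^2-\mu^2)$ on the
rectangle $\lambda/4\le{\rm Re}\,\omega\le4\lambda$,
$|{\rm Im}\,\omega|\le\log\lambda$. The area integral is negligible, uniformly in
$\mu$. By the spectral theorem, up to a negligible term in $L_2$,
 $$u=\frac1{\pi i}\Big(\int_\Gamma-\int_{\overline\Gamma}\Big)
   e^{-it\omega}\tilde\beta(\omega/\lambda)R(\omega)f\,\omega\,d\omega.$$
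Complex conjugation turns the second integral into one of the first type, for the
conjugate bundle and the time $-t$. So it suffices to describe
 $$\int b(\sigma)e^{-it\omega}R(\omega)f\,d\sigma,\qquad
   {\rm supp}\,b\subset[\lambda/2,2\lambda],\quad
   |\partial_\sigma^kb|\lesssim\lambda^{1-k}.$$
We insert \eqref{expansion}.

\emph{Step 2: The remainder.} We have
$R(\omega)=\int_0^\infty e^{i\omega s}A^{-1/2}\sin(s\sqrt A)\,ds$, and the operator
under the integral has norm at most $s$. By Theorem \ref{resolvent}.iii), the term
$R(\omega)Q^mf_0$ leads to $\sigma$-integrals of $e^{i\omega(s+\Phi-t)}$ against
$2\kappa$-regular amplitudes, where $s+\Phi-t\ge s+1$. Integration by parts in
$\sigma$ shows that they are $O(\lambda^{-N}(1+s)^{-3})$. So this term is
negligible.

\emph{Step 3: Complexity.} On $r>12\rho$, the other terms form a bounded number of
integrals
 \begin{equation}\label{chain}
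  \iint e^{i\omega(\Phi(x,\mathbf z)-t)}a(\omega,x,\mathbf z)\,d\mathbf z\,d\sigma.
 \end{equation}
Here $\mathbf z$ consists of at most $m$ points, $\Phi$ is a sum of lengths $\ell$
and radii $r$, and $a$ is a product of at most $m+2$ factors. By partitions of
unity we let each point range over a coordinate box. We multiply by a cut-off
function in $r_x>12\rho$ which equals $1$ for $r_x\ge16\rho$.

We modify \eqref{chain} twice. If the factor $H$ occurs, we multiply its kernel by
$\zeta^c(\lambda^{N'}\ell)$. The singularity $\ell^{-n}$ in \eqref{hankel} is
integrable, so the error is negligible for large $N'$. Then we insert the factor
$\zeta(\lambda^{1-3\kappa}|\Phi-t|)$. This error is negligible too, since each
integration by parts in $\sigma$ gains $\lambda^{-\kappa}$ on its support.

We now apply Lemma \ref{rules} to the new integrand, as a function of
$(x,\mathbf z,\sigma/\lambda)$.
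\begin{itemize}
 \item After multiplication by cut-off functions, $\ell^2$ is $0$-regular. The
  square root is H\"older continuous and has complexity $0$, as one sees by
  discarding an interval $[0,\lambda^{-2N}]$. Hence $\ell$ and $\Phi$ agree, on the
  support of $a$, with functions of complexity $0$.
 \item The function $e^{i\omega s}\zeta(\lambda^{1-3\kappa}|s|)$ of
  $(\sigma/\lambda,s)$ has complexity at most $6\kappa$. Indeed, it is supported in
  $|s|\le2\lambda^{3\kappa-1}$, and on this interval, rescaled to unit length,
  each derivative costs $\lambda^{3\kappa}$. We compose it with $s=\Phi-t$.
 \item By \eqref{hankel}, $f_j(\omega,\ell)\zeta^c(\lambda^{N'}\ell)$ has
  complexity $0$ as a function of $(\sigma/\lambda,\ell)$. We compose it with
  $\ell(x,z)$.
 \item If $f_0=f$, then $f$ has complexity $0$. It is supported in a box of
  Riemannian size $1/\lambda$ and, by elliptic regularity, is smooth at that scale.
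 \item All other factors are $2\kappa$-regular functions of at most $2d+1$
  variables.
\end{itemize}
Thus the integrand has complexity at most $C_1\kappa$, where $C_1$ depends only on
$d$ and $m$.

\emph{Step 4: Concentration.} By the Cauchy--Schwarz inequality, the region
$r\le32\rho$ contributes $O(\rho^{d/2})$ to $\|u\|_1$. We cover the rest by
$O(\log\lambda)$ coordinate boxes, on each of which $r$ is comparable to some
$R\gtrsim\rho$. Let $\psi$ belong to a subordinate partition of unity, supported
in $r\ge16\rho$ and with bounded $D^\alpha$-derivatives, and put $U=\psi u$. We
use the coordinates $(r,Ry)\in\rz^d$, in which the Riemannian measure is
comparable to Lebesgue measure.

By Steps 1--3, $U$ differs negligibly in $L_1$ from a function $\tilde U$ to which
Proposition \ref{spline} applies on every coordinate line. So on each line,
$\tilde U$ is negligibly close in $L_1$ to a piecewise polynomial of degree at
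most $M$ with $O(\lambda^{(C_1+1)\kappa})$ knots.

Choose $\phi\in\cicomp(]-1,1[)$ with integral $1$ and vanishing moments of orders
$1,\ldots,M$. Let $M_i$ be convolution with $\rho^{-1}\phi(\cdot/\rho)$ in the
$i$-th variable. Then $1-M_i$ maps a piecewise polynomial to a function supported
within distance $\rho$ of the knots. We apply the Cauchy--Schwarz inequality on
that set, for each line in the $i$-th direction, and then integrate over the
lines. This gives
 $$\|(1-M_i)U\|_1\lesssim\big(\rho\lambda^{(C_1+1)\kappa}\big)^{1/2}\|U\|
   +\lambda^{-N}.$$

On the other hand, each value of $M_1\cdots M_dU$ is the pairing of $u$ with a
test section $\varphi$ such that $\|A^k\varphi\|\lesssim\rho^{-2k-d/2}$. Since
$u=A^ku_k$ with $\|u_k\|\lesssim\lambda^{-2k}$, and $\lambda\rho=\lambda^\kappa$,
the function $M_1\cdots M_dU$ is negligible. Finally,
 $$U=M_1\cdots M_dU+\sum_{i=1}^dM_1\cdots M_{i-1}(1-M_i)U,$$
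and the $M_i$ are bounded on $L_1$. Summing over the boxes, we obtain
$\|u\|_1\lesssim\lambda^{-1/2+(C_1+2)\kappa}$. As $C_1$ is independent of
$\kappa$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By duality we may assume $p\le2$. Choose an even Schwartz function $\gamma$ with
${\rm supp}\,\hat\gamma\subset[-1,1]$ and without zeros on $[\frac12,2]$, and put
$\gamma_\lambda=\gamma(\sqrt A/\lambda)$. Partition $\intb$ into cells $Z$ of
diameter at most $1/\lambda$ whose $1/\lambda$-neighborhoods $Z^*$ have bounded
overlap. Put
 $$\|g\|_{p,\lambda}=\Big(\sum_Z\|g\|_{L_2(Z)}^p\Big)^{1/p},\qquad
   W=e^{it\sqrt A}(\beta/\gamma^2)(\sqrt A/\lambda)\,\gamma_\lambda.$$
If $g$ is supported in one cell and $\|g\|=1$, then $\gamma_\lambda g$ is a
localized datum. So Proposition \ref{thin} gives
$\|Wg\|_1\lesssim\lambda^{-1/2+\eps}\|g\|_{1,\lambda}$ for all $g$. Also
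$\|Wg\|_2\lesssim\|g\|_{2,\lambda}$. By complex interpolation,
 $$\|Wg\|_p\lesssim\lambda^{-(\frac1p-\frac12)+\eps}\|g\|_{p,\lambda}.$$
By finite propagation speed and the dual form of Lemma \ref{sobolev},
 $$\|\gamma_\lambda f\|_{L_2(Z)}\lesssim
   \lambda^{d(\frac1p-\frac12)}\|f\|_{L_p(Z^*)}.$$
Since $e^{it\sqrt A}\beta(\sqrt A/\lambda)=W\gamma_\lambda$, this proves
\eqref{dyadic} for large $\lambda$. By Lemma \ref{sobolev}, every bounded,
compactly supported function of $A$ maps $L_p$ into $L_2\subset L_p$. This covers
the low frequencies. The last assertion follows by summing over $\lambda=2^j$.
\end{proof}

\begin{remark}
The restriction on $p$ enters only through Lemma \ref{sobolev}. For the Laplacian
on functions, the usual on-diagonal heat kernel bound gives that lemma also for
$p=\infty$. Theorem \ref{main} then holds for $1\le p\le\infty$.
\end{remark}

\section{Example: Failure of the endpoint estimate}\label{example}
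Rays which pass close to a tip are deflected in a direction that depends on the
side on which they miss it. A nearly spherical incoming front can therefore be
stretched a great deal. We use this to show that $\eps$ is needed in Theorem
\ref{main}.

\begin{theorem}\label{failure}
For each $n\ge2$ there is a metric on $S^{n+1}$, smooth except for one point near
which it is an exact cone, such that $(1+\Delta)^{-s_p/2}e^{-10i\sqrt\Delta}$ is
unbounded on $L_p$ for every $1<p<\infty$, $p\ne2$.
\end{theorem}
\begin{proof}
By duality and complex conjugation we may assume $p<2$.

\emph{The metric.} Start with $g_0=dr^2+\mathsf f(r)^2dy^2$ on
$]0,8]\times S^n$, where $\mathsf f(r)=2r$ for $r\le4$ and $\mathsf f(r)=8-r$ for
$r\ge6$. The pole $o=\{r=8\}$ has a Euclidean neighborhood.

Let $\varphi\in\mathcal C^\infty(S^n)$ be small in $\mathcal C^2$. On $1\le r\le4$
the eikonal equation for $g_0$ has a smooth solution which equals $6+\varphi$ at
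$r=2$ and is $\mathcal C^1$-close to $8-r$. We patch it with $8-r$ in the region
$3\le r\le4$ and call the result $S$. Put $g=|dS|^2_{g_0}\,g_0$ for $r\ge1$ and
$g=g_0$ for $r\le1$. Then $g=g_0$ outside $3\le r\le4$, and $|dS|_g=1$.

Hence the unit speed geodesics from $o$ are the gradient lines of $S$ until they
reach $r=2$. They arrive at $(2,y)$ at time $6+\varphi(y)$, with angular momentum
$d\varphi(y)$. The map from the initial direction to $y$ is a diffeomorphism.

Choose disjoint balls in $S^n$, with centers $y_k$ and radii $3s_k\le\frac1{10}$,
such that
 \begin{equation}\label{packing}
  \sum_ks_k^{n-\tau}=\infty\qquad\text{for all }\tau>0.
 \end{equation}
For instance, take disjoint balls of radii $c2^{-j}$, and pack the $j$-th of them
with about $2^{nj^2}$ balls of radius $c2^{-j-j^2}$. Let
$\varphi_0\in\cicomp(]0,3[)$ satisfy $\varphi_0(s)=s$ on $[1,2]$, and put
 $$\varphi(y)=\sum_k\eps_k\,\varphi_0\big(\dist(y,y_k)/s_k\big).$$
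Here $\eps_k>0$ decreases so fast that $\varphi$ is smooth and small in
$\mathcal C^2$, $\eps_k\le cs_k^2$, and $\eps_{k+1}\le\eps_k/10$.

\emph{The front.} Let $(s,v)\in\rz_+\times S^{n-1}$ be polar coordinates about
$y_k$, and let $\Omega_k=\{s_k<s<2s_k\}$. There $\varphi=2b_ks$, where
$b_k=\eps_k/2s_k$. The geodesic through $(2,s,v)$ stays over the meridian
$v={\rm const}$. In the flat cone over that meridian, with angular variable $2s$,
it is a straight line at distance $b_k$ from the tip. At time $10$ it is at
distance $l=4-2b_ks-(4-b_k^2)^{1/2}$ beyond the point closest to the tip. Its
coordinates are then $(r',s',v)$, where
 $$r'=(l^2+b_k^2)^{1/2}=2-2b_ks+O(b_k^2),\qquad
   s'=s+\tfrac12\big(\arccos\tfrac{b_k}2+\arctan\tfrac l{b_k}\big).$$
We have $s'=s+\frac\pi2+O(b_k)$ and $ds'/ds=1+O(b_k^2)$. So these points form an
embedded hypersurface $\Sigma_k$, whose area element is comparable to $ds\,dv$.
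The corresponding solid angle at $o$ is comparable to $s_k^{n-1}ds\,dv$. The ratio
of the two is thus comparable to $J_k=s_k^{1-n}$, uniformly in $k$. Since
$\eps_k/2\le2-r'\le3\eps_k$, the closures of the $\Sigma_k$ are disjoint.

\emph{Test functions.} Fix $K$ and put $b=\min_{k\le K}b_k$. By changing
$\mathsf f$ in $r<b/4$ we obtain a smooth closed manifold $M$. Let
$0\le a_k\le1$ be smooth and compactly supported in the set of directions at $o$
that lead to $\Omega_k$, with $\int a_k\ge cs_k^n$. Let $\delta_k$ be the inverse
Fourier transform of $a_k(\xi/|\xi|)$, cut off near $o$. With a fixed real
$\beta\ne0$ put
 $$W(t)=\sum_{k\le K}J_k^{1-p/2}\,e^{-it\sqrt{\Delta_M}}
   \beta(\sqrt{\Delta_M}/\lambda)\,\delta_k,\qquad
   \mathsf A_K=\sum_{k\le K}s_k^nJ_k^{1-p/2}.$$

We use geometric optics on $M$; see \cite{DuGu} or \cite[Section 29.1]{Ho}. The
distribution $e^{-it\sqrt{\Delta_M}}\delta_k$ is Lagrangian, and the modulus of its
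principal symbol is a half-density transported by the geodesic flow. Hence $W(t)$
is $O(\lambda^{-\infty})$ on $r\le\frac34b$ for $0\le t\le10$. At $t=10$ the
distribution is conormal to $\Sigma_k$, of order $n/2$, and its leading amplitude
is at most $CJ_k^{-1/2}$ with $C$ independent of $k$ and $K$. The area of
$\Sigma_k$ is comparable to $s_k^nJ_k$, and $p'(1-\frac p2)+1-\frac{p'}2=1-\frac p2$.
Therefore
 \begin{equation}\label{upper}
  \limsup_{\lambda\to\infty}\lambda^{\frac1{p'}-\frac{d+1}2}\|W(10)\|_{p'}
  \le C\,\mathsf A_K^{1/p'}.
 \end{equation}

We cut $W$ off in $\frac12b\le r\le\frac34b$ and regard it as a function on $B$.
Let $F\in\cicomp(\rz_+)$ satisfy $F(\mu)=\mu$ on $[\frac12,2]$. By finite
propagation speed, $F(\sqrt\Delta/\lambda)$ and $F(\sqrt{\Delta_M}/\lambda)$ agree
up to $O(\lambda^{-\infty})$ on functions supported in $r\ge b/2$. So
$(\partial_t+i\lambda F(\sqrt\Delta/\lambda))W=O(\lambda^{-\infty})$ in $L_2$.

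Let $f=\beta(\sqrt\Delta/\lambda)\delta_o$. Up to $O(\lambda^{-\infty})$ this is
the corresponding Euclidean function. Thus
$\|(1+\Delta)^{s_p/2}f\|_p\lesssim\lambda^{s_p+d/p'}$, and for large $\lambda$,
 $$|\skp{e^{-10i\sqrt\Delta}f}{W(10)}|=|\skp{f}{W(0)}|+O(\lambda^{-\infty})
   \ge c\lambda^d\mathsf A_K.$$
Since $s_p+\frac d{p'}+\frac{d+1}2-\frac1{p'}=d$, comparison with \eqref{upper}
shows that the norm of the operator in the theorem is at least
$c\,\mathsf A_K^{1/p}$, with $c$ independent of $K$. By \eqref{packing} with
$\tau=(n-1)(1-\frac p2)>0$, we have $\mathsf A_K\to\infty$.
\end{proof}

\section{Application: The Cauchy problem for the wave equation}\label{cauchy}
In this section $1<p<\infty$ and
 \begin{equation}\label{range}
  \Big|\frac1p-\frac12\Big|<\min\Big(\frac1n,\frac{1+\nu_0}{n+1}\Big).
 \end{equation}
For the Laplacian in dimensions two and three, this is no restriction.

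\begin{theorem}\label{solution}
Let $A=\nabla^*\nabla+r^{-2}V$ be bounded below, and let $T>0$. The solution of
 $$\ddot u(t)+Au(t)=f(t),\qquad u(0)=0,\quad\dot u(0)=u_1,$$
initially defined for data in $L_2\cap L_p$, satisfies
 $$\sup_{0\le t\le T}\|u(t)\|_p\le C_T\Big(\|u_1\|_p+\int_0^T\|f(t)\|_p\,dt\Big).$$
\end{theorem}
\begin{proof}
Let $A\ge0$. By \eqref{dyadic}, the dyadic pieces of $A^{-1/2}\sin(t\sqrt A)$ have
norm $O(\lambda^{s_p-1+\eps})$, and $s_p<1$. So the operator is bounded on $L_p$,
and Duhamel's formula gives the estimate. In general we apply this to $A+c\ge0$
with right-hand side $f+cu$, and solve the resulting Volterra equation by
iteration.
\end{proof}

\begin{corollary}
Let $A\ge0$ be of the form \eqref{op} on the infinite cone $\rz_+\times X$, with
$h$, $\nabla$ and $V$ independent of $r$. Under \eqref{range},
 $$\|A^{-1/2}\sin(t\sqrt A)\|_{\calL(L_p)}\le C|t|,\qquad t\in\rz.$$
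\end{corollary}
\begin{proof}
By scaling let $t=1$. By finite propagation speed it suffices to prove a uniform
bound for data supported either in $\{r\le R\}$, for one large $R$, or in a unit
ball outside this set. In the first case we extend $\{r\le R+2\}$ to a compact
conic manifold by doubling, and use Theorem \ref{solution}. In the second case the
coefficients are uniformly smooth and close to the Euclidean ones, and the
estimate for smooth operators \cite{SSS} applies uniformly.
\end{proof}

For magnetic Laplacians $\nu_0\ge\frac{n-1}2$, so \eqref{range} reduces to
$|\frac1p-\frac12|<\frac1n$. This is the theorem of \cite{GWXZ} without the
hypothesis on the injectivity radius.

\section{Appendix: Short geodesics and Hadamard coefficients}
We prove Lemma \ref{geod}. For $z$ in a compact subset of $\intb$ we take the
short geodesics, and the assertions are classical. So we work in $\{r\le r_1\}$,
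with $r_1$ small, and in a chart of $X$.

\emph{The equations.} Let $(\xi,\eta)$ be dual to $(r,y)$, and let $|\eta|$ refer
to $h(r)$. Along a geodesic with affine parameter $t$,
 $$\dot\xi=r^{-3}\mathsf k,\qquad
   \mathsf k=|\eta|^2-\tfrac12r\,\partial_r|\eta|^2\ge\tfrac12|\eta|^2.$$
In particular $r$ is convex. At unit speed, the angle $\alpha$ with $\partial_r$
satisfies $\cos\alpha=\xi$ and $\sin\alpha=|\eta|/r$. Hence
$-\dot\alpha\ge|\eta|/2r^2=\frac12|\dot y|$, which gives b).

Introduce $\mathsf u=1/r$ and the parameter $\tau$ with $dt=r^2d\tau$. Then
$\xi=-\mathsf u'$, and
 \begin{equation}\label{binet}
  \mathsf u''=-\mathsf k\,\mathsf u,\qquad y'=h^{-1}\eta,\qquad
  \eta'=-\tfrac12\partial_y|\eta|^2.
 \end{equation}

\emph{The boundary value problem.} We solve \eqref{binet} on $0\le\tau\le1$ with
endpoints $z$ and $x$. Put $\bar{\mathsf u}=(1-\tau)/r_z+\tau/r_x$ and
$\mathsf u=\bar{\mathsf u}\,\mathsf v$. The first equation becomes
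 \begin{equation}\label{green}
  \mathsf v=1+\calG(\mathsf k\mathsf v),\qquad
  (\calG f)(\tau)=\frac1{\bar{\mathsf u}(\tau)}\int_0^1
  G_0(\tau,\tau')\,\bar{\mathsf u}(\tau')f(\tau')\,d\tau',
 \end{equation}
where $G_0$ is the Dirichlet Green function of $-\partial_\tau^2$. We have
$G_0(\tau,\tau')\le\tau(1-\tau)$ and
$\tau(1-\tau)(r_x^{-1}+r_z^{-1})\le\bar{\mathsf u}(\tau)$. Moreover every
$D^\alpha$-derivative of $\bar{\mathsf u}$ is at most $\bar{\mathsf u}$ in modulus.
Hence $\calG$ and all its $D^\alpha$-derivatives are bounded on $\mathcal C[0,1]$,
whatever the ratio $r_x/r_z$.

We integrate the equation for $\eta$, determine $\eta(0)$ from the condition
$\int_0^1h^{-1}\eta\,d\tau=y_x-y_z$, and insert the resulting $\eta$ in the
integrated equation for $y$. Together with \eqref{green} and
$r=1/(\bar{\mathsf u}\mathsf v)$, this is a fixed point problem for
$(\mathsf v,y,\eta)$ in $\mathcal C[0,1]$. Since $\mathsf k$ and $\eta'$ are
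quadratic in $\eta$, the map is a contraction of a fixed small ball about
$(1,y_z,0)$ as soon as $|y_x-y_z|$ is small. All its derivatives with respect to
the unknowns and to $(\log r_x,\log r_z,y_x,y_z)$ are bounded. So the fixed point
has bounded $D^\alpha$-derivatives, and
 $$|\eta|\lesssim|y_x-y_z|,\qquad|\mathsf v-1|\lesssim|y_x-y_z|^2.$$
This defines $\gamma_{xz}$.

Conversely, take any geodesic in $\{r\le r_1\}$ whose projection to $X$ is
sufficiently short, and normalize $\tau$ to $[0,1]$. Since $r$ is convex and
$d\log|\eta|=O(|dr|)$, the function $|\eta|$ is comparable to a constant, and so it
is small. By \eqref{green}, $\mathsf v-1$ is small too. The geodesic is therefore
the fixed point. It follows that the construction is independent of the chart, and
that it is compatible with subarcs and with the short geodesics in the interior.
For a small $\delta_1$, we let $\calU$ consist of the pairs for which $\gamma_{xz}$
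stays in $\{d_0(\cdot,z)<\delta_1\}$.

\emph{Proof of} a). Write $f=O_D(w)$ if $|D^\alpha f|\lesssim w$ for all $\alpha$.
Integrating \eqref{binet}, we get $\xi=O_D(r_x^{-1}+r_z^{-1})$. The total affine
parameter $t_1=\int_0^1r^2d\tau$ is $O_D(r_xr_z)$ and comparable to $r_xr_z$,
because $\int_0^1\bar{\mathsf u}^{-2}d\tau=r_xr_z$. Now a) follows from
 $$\ell^2=t_1^2\big(\xi^2+r^{-2}|\eta|^2\big),\qquad
   d_x(\ell^2/2)=t_1(\xi\,dr+\eta\,dy)\big|_{\tau=1},$$
and from the corresponding formula at $z$.

\emph{Proof of} c). Let $s(\tau)=t_1^{-1}\int_0^\tau r^2$ be the fraction of arc
length. The functions $\log s$ and $\log s'$ have bounded $D^\alpha$-derivatives
for $|\alpha|\ge1$, and
 \begin{equation}\label{arc}
  s\approx\frac{\tau\,r(\tau)}{r_x},\qquad s'\approx\frac{r(\tau)^2}{r_xr_z}.
 \end{equation}
Let $\Pi$ be parallel transport along $\gamma_{xz}$. In the radial trivialization
its equation involves only $y'$, so $\Pi=O_D(1)$. The transport equations are
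solved by $u_0=e^\vartheta\Pi$ and
 $$\vartheta=-\frac12\int_0^1\mathsf m\,\frac{ds}s,\qquad
   u_0^{-1}u_j=-\int_0^1s^{j-1}\,u_0^{-1}Au_{j-1}\,ds,$$
where the integrands are evaluated at $(\gamma_{xz}(\tau),z)$.

By a), $\mathsf m=O_D(1+r_z/r_x)$. With \eqref{arc}, the integrand of $\vartheta$
with respect to $\tau$ is therefore $O_D(\tau^{-1}(1+r(\tau)/r_z))$. Its integral
over $\tau\ge\tau_0:=\min(\frac12,r_x/r_z)$ is $O_D(\mathsf l)$, where
$\mathsf l=2+|\log(r_x/r_z)|$.

For $\tau\le\tau_0$ we have $r(\tau)\approx r_z$ and
$\partial_\tau(\log r,y)=O_D(1/\tau_0)$. Since $\mathsf m$ vanishes on the
diagonal, it is $O_D(\tau/\tau_0)$ there. So this part of the integral is
$O_D(1)$, and $\vartheta=O_D(\mathsf l)$. In particular $|u_0|\le\lambda^C$ for
$r_x,r_z\ge1/\lambda$.

We claim that every $D^\alpha$-derivative of $u_0^{-1}u_j$ is bounded by
$(r_xr_z)^{-j}$ times a power of $\mathsf l$. Assume this for $j-1$. The operator
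$r^2A$ is totally characteristic with bounded coefficients. So, up to powers of
$\mathsf l$, the integrand for $u_0^{-1}u_j$ and its derivatives are bounded by
 $$s^{j-1}\,r(\tau)^{-2}\,\big(r(\tau)r_z\big)^{1-j}\,s'\lesssim(r_xr_z)^{-j},$$
by \eqref{arc}. This proves the claim, and c) follows.\qed

\section{Notation}\label{notation}
Throughout, $n=\dim X$, $d=n+1$, and $\frac1p+\frac1{p'}=1$. The Laplacian
$\Delta$ is nonnegative. We write $\|\cdot\|_p$ for the norm of $L_p(B)$ and
$\|\cdot\|$ for the norm of $L_2$. Kernels refer to the Riemannian measure, and
statements about sections refer to their components in local trivializations that
are smooth up to the boundary. A point $x$ of the collar has coordinates
$(r_x,y_x)$. For functions of several points, $D^\alpha$ acts in all of them, while
$D_x$ is a single totally characteristic derivative in $x$.

We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $\lambda$, of the
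points, of $t\in[-T,T]$, and of the localized datum; $a\approx b$ means
$a\lesssim b\lesssim a$. The constants may depend on $T$, $\kappa$, the bounds
$C_k$ for the datum, and the orders of differentiation and approximation. In a
bound $C_\alpha\lambda^{C+\mu|\alpha|}$, the exponent $C$ does not depend on
$\alpha$. Finally, $O(\lambda^{-\infty})$ means $O(\lambda^{-N})$ for every $N$.

\end{document}
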